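\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{Thm:btt}{Theorem \ref{thm:btt}}
\newtheorem*{Thm:poly}{Theorem \ref{thm:poly}}
\newtheorem*{Thm:one}{Theorem \ref{thm:one}}
\newtheorem*{Thm:enum}{Theorem \ref{thm:enum}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{problem}{Open Problem}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\mc}{\mathcal}
\newcommand{\from}{\colon}
\newcommand{\qlt}{\preccurlyeq}
\newcommand{\res}{\mathord{\upharpoonright}}
\newcommand{\LongIff}{\;\Longleftrightarrow\;}

\title{Universal Countable Borel Quasi-Orders from Computability Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

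\begin{document}

\begin{abstract}
Williams showed that there is a universal countable Borel quasi-order, and asked whether any of the reducibilities of computability theory is one. Turing reducibility has since been shown not to be universal, and none of the reducibilities introduced by Post was known to be.

Our main result is that bounded truth-table reducibility is a universal countable Borel quasi-order. In particular, bounded truth-table equivalence is a universal countable Borel equivalence relation. The same coding shows that polynomial-time many-one and polynomial-time Turing reducibility are universal, and that every well-founded countable Borel partial order is Borel reducible to one-one reducibility. We do not decide whether one-one reducibility is universal.

Finally, we drop the requirement that reductions be Borel, and prove in ZFC that every locally countable partial order of size at most $2^{\aleph_0}$ embeds into the enumeration degrees. This is the statement that Sacks conjectured for the Turing degrees.
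\end{abstract}

\maketitle

\section{Introduction}

A quasi-order is \emph{locally countable} if each point has only countably many predecessors. A locally countable quasi-order on a standard Borel space $X$ that is Borel in $X^2$ is called a \emph{countable Borel quasi-order}. Computability theory supplies many examples. The oldest are the five reducibilities studied by Post \cite{Post}, each of which implies the next:
\[ \leq_1,\quad \leq_m,\quad \leq_{btt},\quad \leq_{tt},\quad \leq_T. \]

\begin{definition}\hfill

a) Let $Q$ and $R$ be quasi-orders on standard Borel spaces $X$ and $Y$. A \emph{Borel reduction} of $Q$ to $R$ is a Borel map $F\from X\to Y$ with $x\mathrel{Q}y\Leftrightarrow F(x)\mathrel{R}F(y)$ for all $x,y\in X$.

b) A countable Borel quasi-order is \emph{universal} if every countable Borel quasi-order has a Borel reduction to it.
\end{definition}

Williams \cite{W} proved that universal countable Borel quasi-orders exist, and that embeddability of finitely generated groups is one. He closed by asking whether any of $\leq_1$, $\leq_T$ and their relatives is universal. If a quasi-order is universal, then so is its associated equivalence relation. A positive answer therefore also bears on the older question of Dougherty and Kechris \cite{DK}: which equivalence relations from computability theory are universal?

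For Post's reducibilities, the results so far have pointed to a negative answer. Lutz and Siskind \cite{LS} showed that $\leq_T$ is not universal, and Higuchi and Lutz \cite{HL} found a countable Borel partial order of height three with no Borel reduction to it. Steifer \cite{St} has now shown that $\equiv_T$ is not universal either. Marks \cite{M2} proved that many-one, truth-table, Turing and enumeration equivalence are not universal by way of uniform reductions. The positive results lie elsewhere: arithmetic reducibility is universal (see \cite{MSS,HL}), and so are polynomial-time Turing equivalence \cite{M1} and recursive isomorphism on $3^\N$ \cite{M2}.

Our main result answers Williams's question positively for the reducibility in the middle of Post's list.

\begin{Thm:btt}
Bounded truth-table reducibility is a universal countable Borel quasi-order. So are bounded disjunctive, bounded conjunctive, bounded positive, bounded linear and bounded-query Turing reducibility.
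\end{Thm:btt}

It follows that $\equiv_{btt}$ is a universal countable Borel equivalence relation. The proof exploits the fact that the number of queries multiplies when reductions are composed. We code a point $y$ by a set $F(y)$ that contains a copy of $F(x)$ for each predecessor $x$ of $y$, with every bit of the copy hidden in one of several places chosen at random. A few queries undo one level of hiding, but no fixed number of queries undoes all levels.

Replacing hiding by padding, we extend Marks's theorem on polynomial-time equivalence to the underlying quasi-orders.

\begin{Thm:poly}
Polynomial-time many-one reducibility and polynomial-time Turing reducibility are universal countable Borel quasi-orders.
\end{Thm:poly}

We have not been able to decide whether $\leq_1$ is universal. We do show that the obstruction of Higuchi and Lutz cannot apply to it. Call a quasi-order \emph{hyperfinite} if it is an increasing union of Borel quasi-orders in which each point has finitely many predecessors.

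\begin{Thm:one}
Every hyperfinite quasi-order, and in particular every well-founded countable Borel partial order, is Borel reducible to $\leq_1$.
\end{Thm:one}

The question of universality was first asked without any definability requirement. In 1963 Sacks \cite{Sacks} conjectured that every locally countable partial order of size at most $\cc=2^{\aleph_0}$ embeds into the Turing degrees, and proved this under the continuum hypothesis. Groszek and Slaman \cite{GS} showed that the natural transfinite construction can break down when that hypothesis fails. For the many-one degrees the statement holds in ZFC, by the work of Ershov and Palyutin \cite{Er,Pa}. We prove it for the enumeration degrees, the standard extension of the Turing degrees.

\begin{Thm:enum}
Every locally countable partial order of size at most $\cc$ embeds into the enumeration degrees.
\end{Thm:enum}

Section \ref{sec:coding} sets up the coding and proves the diagonalization lemma on which the Borel results depend. We apply it to bounded reducibilities in section \ref{sec:btt}, to polynomial-time reducibilities in section \ref{sec:poly}, and to $\leq_1$ in section \ref{sec:one}. Section \ref{sec:enum} treats the enumeration degrees and can be read independently. In section \ref{sec:final} we explain why the coding cannot show that $\leq_1$ is universal.

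\section{A coding of quasi-orders by sets}\label{sec:coding}

Until the end of section \ref{sec:one}, we fix a countable Borel quasi-order $\qlt$ on a standard Borel space $X$. By the Lusin--Novikov theorem there are Borel maps $\varphi_2,\varphi_3,\ldots\from X\to X$ such that
\begin{equation}\label{eq:gen}
x\qlt y\LongIff(\exists i\geq2)\ x=\varphi_i(y);
\end{equation}
see the proof of \cite[Theorem 2.1]{W}. It is convenient to start the indices at $2$.

A \emph{word} is a finite sequence of integers that are all at least $2$. For $y\in X$ we put $y_\emptyset=y$ and $y_{iw}=(\varphi_i(y))_w$, so that $y_w\qlt y$ for every word $w$. The \emph{cost} $c(w)$ is the product of the letters of $w$, with $c(\emptyset)=1$. Only finitely many words have cost below a given bound.

The plan is to give each point a generic label, and to code $y$ by storing the labels of all the points $y_w$. Codings of this shape go back to \cite{DK,MSS,M1}. What will matter for us is where the labels are stored.

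\begin{definition}
A \emph{layout} consists of a countable set $\Omega$ of \emph{positions}, an infinite set $L\subseteq\Omega$ of \emph{leaves}, and injections $e_i\from\Omega\to\Omega\setminus L$, for $i\geq2$, with pairwise disjoint ranges.

For $w=i_1\cdots i_d$, let $e_w=e_{i_1}\circ\cdots\circ e_{i_d}$. A position $e_w(n)$ with $n\in L$ is \emph{live}, and $w$ is its \emph{type}. All other positions are \emph{dead}.
\end{definition}

By induction on the length of $w$, the position $e_w(n)$ determines both $w$ and $n$. So given a layout and a Borel map $g\from X\to2^L$, we may define a Borel map $F_g\from X\to2^\Omega$ by
\[ F_g(y)(e_w(n))=g(y_w)(n),\qquad F_g(y)(u)=0\text{ if $u$ is dead}. \]
Since $F_g(y)\res L=g(y)$, this map is injective whenever $g$ is.

\begin{lemma}\label{lem:copy}
$F_g(\varphi_i(y))=F_g(y)\circ e_i$ for all $y\in X$ and $i\geq2$.
\end{lemma}
\begin{proof}
At $u=e_w(n)$, both sides equal $g(y_{iw})(n)$. If $e_i(u)$ is live, then its type begins with $i$, and so $u$ is live. Hence both sides vanish at a dead position $u$.
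\end{proof}

Next we isolate the maps against which we can diagonalize. Roughly, these are the maps that now and then see the labels of only finitely many points.

\begin{definition}
A nonempty set $W$ of words is \emph{tame} if there is a countable family of functions $\tau\from W\to\{1,\ldots,m_\tau\}$, called \emph{patterns}, with the following property. For each $y\in X$ there are a pattern $\tau$ and distinct points $z_1,\ldots,z_{m_\tau}\qlt y$ such that $y_w=z_{\tau(w)}$ for all $w\in W$.
\end{definition}

Every finite nonempty set of words is tame. If $\Phi\from2^\Omega\to2^\Omega$ is continuous and $J\subseteq\Omega$ is finite, then $\Phi(A)\res J$ depends on only finitely many bits of $A$. We write $Q_\Phi(J)$ for the set of positions on which it depends.

\begin{definition}
A continuous map $\Phi\from2^\Omega\to2^\Omega$ is \emph{shallow} for a given layout if there is a tame set $W$ with the following property. Every finite set of leaves is disjoint from some finite $J\subseteq L$ such that $Q_\Phi(J)$ contains fewer than $|J|$ live positions whose type is not in $W$.
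\end{definition}

We will use Mycielski's theorem \cite[Theorem 19.1]{K}. It states that if $Z$ is a nonempty perfect Polish space and $R_j\subseteq Z^{m_j}$ is comeager for each $j\in\N$, then there is a Cantor set $C\subseteq Z$ such that, for each $j$, every $m_j$-tuple of distinct elements of $C$ lies in $R_j$.

\begin{lemma}\label{lem:diag}
Fix a layout and a countable set $\mc C$ of shallow maps. There is a Borel injection $g\from X\to2^L$ such that $F_g(x)\neq\Phi(F_g(y))$ whenever $x\not\qlt y$ and $\Phi\in\mc C$.
\end{lemma}
\begin{proof}
For each $\Phi\in\mc C$, choose a tame set $W$ witnessing that $\Phi$ is shallow, together with its patterns. Let $\tau\from W\to\{1,\ldots,m\}$ be one of these patterns. Say that $A\in2^\Omega$ \emph{fits} a tuple $\vec t=(t_1,\ldots,t_m)\in(2^L)^m$ if $A$ vanishes on the dead positions and
\[ A(e_w(n))=t_{\tau(w)}(n)\quad\text{for all }w\in W\text{ and }n\in L. \]
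Nothing is required at the other live positions. For a finite set $J\subseteq L$, put
\[ V_J(\vec t\,)=\{\Phi(A)\res J\mid A\text{ fits }\vec t\,\}. \]
Let $O_{\Phi,\tau}\subseteq(2^L)^{m+1}$ consist of the tuples $(s,\vec t\,)$ such that $s\res J\notin V_J(\vec t\,)$ for some finite $J\subseteq L$.

Since $Q_\Phi(J)$ is finite, $V_J(\vec t\,)$ depends on only finitely many bits of $\vec t$. Thus $O_{\Phi,\tau}$ is open. To see that it is dense, fix $\vec t$ and finitely many bits of $s$. Choose $J$ as in the definition of shallowness, disjoint from the leaves at which $s$ has been fixed. The sets that fit $\vec t$ agree on all but at most $|J|-1$ positions of $Q_\Phi(J)$, so $|V_J(\vec t\,)|\leq2^{|J|-1}$. We can therefore choose $s\res J$ outside $V_J(\vec t\,)$.

Apply Mycielski's theorem to the countably many sets $O_{\Phi,\tau}$ to obtain a Cantor set $C\subseteq2^L$, and let $g\from X\to C$ be a Borel injection.

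Now suppose that $x\not\qlt y$ and $\Phi\in\mc C$. Let $\tau$ and $z_1,\ldots,z_m$ be as in the definition of tameness for $y$. As each $z_j\qlt y$, the points $x,z_1,\ldots,z_m$ are distinct. Hence
\[ (g(x),g(z_1),\ldots,g(z_m))\in O_{\Phi,\tau}. \]
The set $F_g(y)$ fits $(g(z_1),\ldots,g(z_m))$. So for some finite $J\subseteq L$ we have
\[ \Phi(F_g(y))\res J\neq g(x)\res J=F_g(x)\res J.\qedhere \]
\end{proof}

By \eqref{eq:gen} and Lemmas \ref{lem:copy} and \ref{lem:diag}, a universality proof now comes down to finding a layout with two properties. Passing from $F_g(y)$ to $F_g(y)\circ e_i$ must be an allowed reduction, and every allowed reduction must be shallow.

\section{Bounded truth-table reducibility}\label{sec:btt}

We first recall the reducibilities involved.

\begin{definition}
Let $A,B\in2^\N$. Then $A\leq_{btt}B$ if there are $k\in\N$ and a computable assignment, to each $n$, of numbers $m_1,\ldots,m_j$ with $j\leq k$ and a Boolean function $\beta$ such that
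\[ A(n)=\beta(B(m_1),\ldots,B(m_j)). \]
Requiring $\beta$ always to be a disjunction, a conjunction, a monotone function, or a sum modulo $2$ gives the \emph{bounded disjunctive}, \emph{conjunctive}, \emph{positive} and \emph{linear} reducibilities $\leq_{bd}$, $\leq_{bc}$, $\leq_{bp}$ and $\leq_{bl}$.

We write $A\leq_{bq}B$ if, for some $k$, an oracle machine computes $A$ from $B$ making at most $k$ queries on each input. This is \emph{bounded-query Turing reducibility}.
\end{definition}

These are all countable Borel quasi-orders, and $\leq_{bq}$ contains the others.

Call a continuous map $\Phi$ \emph{local} if there is a $k$ such that $|Q_\Phi(\{u\})|\leq k$ for all $u$. Given an oracle machine $M$ and $k\in\N$, let $\Phi_{M,k}(B)(u)=1$ if $M^B(u)$ halts with output $1$ after at most $k$ queries, and let it be $0$ otherwise. Each query is determined by the input and the earlier answers, so this bit depends on fewer than $2^k$ bits of $B$. Thus the maps $\Phi_{M,k}$ form a countable set $\mc B$ of local maps, and
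\begin{equation}\label{eq:bq}
A\leq_{bq}B\ \Longrightarrow\ A=\Phi(B)\text{ for some }\Phi\in\mc B.
\end{equation}

We will choose the maps $e_i$ at random. The next lemma says that this defeats a local map as long as positions far from the leaves are rarely live.

\begin{lemma}\label{lem:random}
Fix $\Omega$ and $L$, and suppose that the maps $e_i$ of a layout are chosen at random. Let $W_2,W_3,\ldots$ be tame sets. Assume that for all $K\geq2$ and $u\in\Omega$,
\[ \Pr(u\text{ is live and its type is not in }W_K)\leq1/K. \]
Then each local map is almost surely shallow.
\end{lemma}
\begin{proof}
Suppose that $|Q_\Phi(\{u\})|\leq k$ for all $u$. For $n\in L$, let $E_{K,n}$ be the event that every live position in $Q_\Phi(\{n\})$ has its type in $W_K$. By the union bound, $\Pr(E_{K,n})\geq1-k/K$. By Fatou's lemma applied to the complements, with probability at least $1-k/K$ the event $E_{K,n}$ occurs for infinitely many $n$. In that case $\Phi$ is shallow, as witnessed by $W_K$ and the corresponding singletons $J=\{n\}$. Since $K$ is arbitrary, the result follows.
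\end{proof}

\begin{theorem}\label{thm:btt}
Bounded truth-table reducibility is a universal countable Borel quasi-order. So are bounded disjunctive, bounded conjunctive, bounded positive, bounded linear and bounded-query Turing reducibility.
\end{theorem}
\begin{proof}
Let $L=\N$. Let $\Omega$ be the smallest set of formal expressions that contains $L$ and contains the triple $(i,r,u)$ whenever $i\geq2$, $0\leq r<i$ and $u\in\Omega$. We identify $2^\Omega$ with $2^\N$ by a computable bijection.

For each pair $(i,u)$, choose $\theta(i,u)\in\{0,\ldots,i-1\}$ uniformly and independently, and put
\[ e_i(u)=(i,\theta(i,u),u). \]
This is a layout. Note that if $r\neq\theta(i,u)$, then $(i,r,u)$ is neither a leaf nor in the range of any $e_j$, and so is dead.

Each position $u_0\in\Omega$ can be unwound in exactly one way as
\begin{equation}\label{eq:unwind}
u_0=(i_1,r_1,u_1),\quad u_1=(i_2,r_2,u_2),\quad\ldots,\quad u_{d-1}=(i_d,r_d,u_d),\quad u_d\in L.
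\end{equation}
It is live if and only if $r_j=\theta(i_j,u_j)$ for $1\leq j\leq d$, and its type is then $w=i_1\cdots i_d$. The expressions $u_1,\ldots,u_d$ are distinct, so these $d$ events are independent. Hence $u_0$ is live with probability $1/c(w)$.

Thus Lemma \ref{lem:random} applies to the finite sets $W_K=\{w\mid c(w)\leq K\}$. As $\mc B$ is countable, we may fix a $\theta$ for which every member of $\mc B$ is shallow. Let $g$ be given by Lemma \ref{lem:diag} for $\mc B$, and let $F=F_g$.

If $x\not\qlt y$, then $F(x)\not\leq_{bq}F(y)$ by \eqref{eq:bq}. If $x\qlt y$, then $x=\varphi_i(y)$ for some $i$. By Lemma \ref{lem:copy}, one of the $i$ bits $F(y)(i,r,u)$ with $r<i$ is a copy of $F(x)(u)$. The others lie at dead positions and are $0$. Therefore
\[ F(x)(u)=\bigvee_{r<i}F(y)(i,r,u)=\sum_{r<i}F(y)(i,r,u) \]
for every $u\in\Omega$. The list of queries is computable from $u$ without any knowledge of $\theta$, and it has length $i$. So $F(x)\leq_{bd}F(y)$ and $F(x)\leq_{bl}F(y)$.

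This shows that $F$ is a Borel reduction of $\qlt$ to each of $\leq_{bd}$, $\leq_{bl}$, $\leq_{bp}$, $\leq_{btt}$ and $\leq_{bq}$. Complementation turns disjunctions into conjunctions and preserves $\leq_{bq}$. Hence $y\mapsto1-F(y)$ is a Borel reduction of $\qlt$ to $\leq_{bc}$.
\end{proof}

\begin{cor}
$\equiv_{btt}$ is a universal countable Borel equivalence relation.
\end{cor}
\begin{proof}
If $\qlt$ is an equivalence relation, then a reduction of $\qlt$ to $\leq_{btt}$ is also a reduction of $\qlt$ to $\equiv_{btt}$.
\end{proof}

Combining Theorem \ref{thm:btt} with the main theorem of \cite{W} gives the following.

\begin{cor}
$\leq_{btt}$ is Borel bireducible with embeddability of finitely generated groups.
\end{cor}

\begin{remark}
The Borelness of $\qlt$ was used only to make $F$ Borel. The same proof, with arbitrary maps $\varphi_i$ and $g$, shows in ZFC that every locally countable partial order of size at most $\cc$ embeds into the bounded truth-table degrees.
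\end{remark}

\section{Polynomial-time reducibilities}\label{sec:poly}

We now turn to sets of binary strings. Here no randomness is needed. Following Marks \cite{M1}, we pad strings so that the degree of the padding multiplies under composition. A reduction can still reach the first few bits of the label of a distant predecessor. There are too few such bits for this to help, and this is why the definition of shallowness allows sets $J$ with more than one element.

\begin{theorem}\label{thm:poly}
Polynomial-time many-one reducibility and polynomial-time Turing reducibility are universal countable Borel quasi-orders.
\end{theorem}
\begin{proof}
Let $\Omega$ be the set of finite binary strings, let $L$ be the set of strings beginning with $0$, and put
\[ e_i(u)=1^i\,0\,u\,1\,0^{(|u|+1)^i}. \]
This is a layout, and each $e_i$ is computable in polynomial time. Since $|e_i(u)|\geq(|u|+1)^i$, induction gives
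\begin{equation}\label{eq:length}
|e_w(n)|\geq(|n|+1)^{c(w)}
\end{equation}
for every nonempty word $w$ and every leaf $n$.

Given an oracle machine $M$ and $k\geq1$, let $\Psi_{M,k}(B)(u)=1$ if $M^B(u)$ halts with output $1$ without making a query longer than $(|u|+2)^k$, and let it be $0$ otherwise. This map is continuous. If $A$ is polynomial-time Turing reducible to $B$, then $A=\Psi_{M,k}(B)$ for some $M$ and $k$.

We claim that $\Psi=\Psi_{M,k}$ is shallow, as witnessed by $W=\{w\mid c(w)\leq2k\}$. Let $J$ be the set of the $2^{\ell-1}$ leaves of length $\ell$. Suppose that $e_w(n)\in Q_\Psi(J)$ and $c(w)>2k$. By \eqref{eq:length},
\[ (|n|+1)^{c(w)}\leq(\ell+2)^k. \]
This has two consequences. First, $|n|+1\leq\sqrt{\ell+2}$, which leaves at most $2^{\sqrt{\ell+2}}$ possibilities for $n$. Second, $2^{c(w)}\leq(\ell+2)^k$, because $|n|\geq1$. The sum of the letters of a word is at most its cost, so for an integer $C$ there are at most $2^C$ words of cost at most $C$. This leaves at most $(\ell+2)^k$ possibilities for $w$.

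Thus $Q_\Psi(J)$ contains at most $(\ell+2)^k2^{\sqrt{\ell+2}}$ live positions with type outside $W$. For all large $\ell$ this is less than $|J|$, which proves the claim.

Let $g$ be given by Lemma \ref{lem:diag} for the maps $\Psi_{M,k}$. If $x\qlt y$, then by Lemma \ref{lem:copy} some $e_i$ is a polynomial-time many-one reduction of $F_g(x)$ to $F_g(y)$. If $x\not\qlt y$, then $F_g(x)$ is not polynomial-time Turing reducible to $F_g(y)$.
\end{proof}

\begin{remark}
The maps $e_i$ are injective and length-increasing, and the running time of $M$ played no role. So every countable Borel quasi-order is universal if it contains length-increasing polynomial-time one-one reducibility and is contained in Turing reducibility with queries of polynomial length.
\end{remark}

\section{One-one reducibility}\label{sec:one}

A one-one reduction has to know where the bit it wants is stored. So we may no longer choose $\theta(i,u)$ separately for each $u$, but we may still make one random choice for each $i$. This hides the maps $\varphi_i$ with large index, and a finiteness hypothesis will take care of the rest.

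\begin{theorem}\label{thm:one}
Every hyperfinite quasi-order, and in particular every well-founded countable Borel partial order, is Borel reducible to $\leq_1$.
\end{theorem}
\begin{proof}
Let $W_K$ be the set of words whose letters are all at most $K$. We first arrange that
\begin{equation}\label{eq:finite}
\{y_w\mid w\in W_K\}\text{ is finite for all }y\in X\text{ and }K\geq2.
\end{equation}
Suppose that $\qlt$ is the increasing union of Borel quasi-orders $\qlt_n$ with finite sets of predecessors. Choose maps as in \eqref{eq:gen} for each $\qlt_n$, and let $\varphi_2,\varphi_3,\ldots$ list all of them. Then for each $K$ there is an $n$ with $y_w\qlt_ny$ for all $y$ and all $w\in W_K$, which gives \eqref{eq:finite}.

If $\qlt$ is a well-founded partial order, then \eqref{eq:finite} holds for any choice of the $\varphi_i$. Otherwise, K\"onig's lemma would give an infinite sequence of distinct points, each the image of the previous one under one of $\varphi_2,\ldots,\varphi_K$, and this sequence would be strictly descending. In particular $\qlt$ is hyperfinite, being the union of the quasi-orders generated by $\varphi_2,\ldots,\varphi_K$.

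Each $W_K$ is now tame. To see this, list the set in \eqref{eq:finite} without repetitions as $z_1,\ldots,z_m$, where $z_1=y$. The maps $\varphi_2,\ldots,\varphi_K$ induce maps from $\{1,\ldots,m\}$ to itself, and these determine the function $\tau$ for which $y_w=z_{\tau(w)}$. So only countably many functions $\tau$ arise.

Take $\Omega$ and $L$ as in the proof of Theorem \ref{thm:btt}. For each $i\geq2$, choose $\theta(i)\in\{0,\ldots,i-1\}$ uniformly and independently, and put
\[ e_i(u)=(i,\theta(i),u). \]
Consider a position unwound as in \eqref{eq:unwind}, with $i_j>K$ for some $j$. It can be live only if $r_j=\theta(i_j)$, and this has probability less than $1/K$. By Lemma \ref{lem:random}, we may fix a $\theta$ for which every member of $\mc B$ is shallow. Let $g$ be given by Lemma \ref{lem:diag} for $\mc B$.

Each individual $e_i$ is a computable injection, so $x\qlt y$ implies $F_g(x)\leq_1F_g(y)$. If $x\not\qlt y$, then $F_g(x)\not\leq_{bq}F_g(y)$, and so $F_g(x)\not\leq_1F_g(y)$.
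\end{proof}

\begin{cor}
$\leq_T$ is Borel reducible to $\leq_1$, but $\leq_1$ is not Borel reducible to $\leq_T$.
\end{cor}
\begin{proof}
The Turing jump is a Borel reduction of $\leq_T$ to $\leq_1$. Higuchi and Lutz \cite{HL} proved that some countable Borel partial order of height three is not Borel reducible to $\leq_T$. That order is well-founded, so it is Borel reducible to $\leq_1$.
\end{proof}

\section{Enumeration reducibility}\label{sec:enum}

In this section we work in ZFC and allow arbitrary maps. Recall that an \emph{enumeration operator} is a computably enumerable set $\Gamma$ of pairs $(n,D)$, where $D\subseteq\N$ is finite. It acts on subsets of $\N$ by
\[ \Gamma(B)=\{n\mid(n,D)\in\Gamma\text{ for some }D\subseteq B\}, \]
and $A\leq_eB$ means that $A=\Gamma(B)$ for some $\Gamma$. Clearly $B\subseteq B'$ implies $\Gamma(B)\subseteq\Gamma(B')$.

\begin{theorem}\label{thm:enum}
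Every locally countable partial order of size at most $\cc$ embeds into the enumeration degrees.
\end{theorem}

We build the embedding by a recursion of length at most $\cc$. At each step we need an upper bound for countably many sets that preserves fewer than $\cc$ non-reductions. As in \cite{Er,Pa}, it suffices to find $\cc$ candidates such that each non-reduction rules out only countably many of them.

Our candidates will form a chain under inclusion, and between any two of them will lie a set that uses only finitely many of the given sets. This elaborates a familiar property of left cuts and semirecursive sets; see Jockusch \cite{J} and Kalimullin \cite{Kal}.

For $\sigma\in2^{<\N}$ and a finite or infinite binary sequence $\alpha$, say that $\sigma$ is \emph{left of} $\alpha$ if there is a string $\tau$ with $\tau0\subseteq\sigma$ and $\tau1\subseteq\alpha$. Given sets $B_0,B_1,\ldots\subseteq\N$, a computable set $R\subseteq\N$, and a finite or infinite binary sequence $\alpha$, define
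\[ U_\alpha^R=\bigl\{(\sigma,k)\bigm| |\sigma|\in R,\text{ and either $\sigma$ is left of $\alpha$, or $\sigma\subsetneq\alpha$ and $k\in B_{|\sigma|}$}\bigr\}. \]
We view this as a subset of $\N$ by a computable bijection. If $\alpha$ is infinite and $n\in R$, then $k\mapsto(\alpha\res n,k)$ shows that $B_n\leq_1U_\alpha^R$.

\begin{lemma}\label{lem:sandwich}
Suppose that $Y\not\leq_eZ\oplus\bigoplus_{n\in E}B_n$ for every finite $E\subseteq R$. Then there are only countably many $\alpha\in2^\N$ with $Y\leq_eZ\oplus U_\alpha^R$.
\end{lemma}
\begin{proof}
It is enough to show that each operator $\Gamma$ works for at most one $\alpha$. Suppose that
\[ \Gamma(Z\oplus U_\alpha^R)=Y=\Gamma(Z\oplus U_\beta^R), \]
where $\tau0\subseteq\alpha$ and $\tau1\subseteq\beta$. We claim that
\[ U_\alpha^R\subseteq U_{\tau1}^R\subseteq U_\beta^R. \]
The second inclusion holds because $\tau1\subseteq\beta$. For the first, let $(\sigma,k)\in U_\alpha^R$. If $\sigma\subseteq\tau$, then $k\in B_{|\sigma|}$, and so $(\sigma,k)\in U_{\tau1}^R$. Otherwise $\sigma$ is left of $\tau$ or extends $\tau0$, and in both cases it is left of $\tau1$.

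By monotonicity, $Y=\Gamma(Z\oplus U_{\tau1}^R)$. But $U_{\tau1}^R$ is enumeration reducible to the join of the finitely many $B_n$ with $n\in R$ and $n\leq|\tau|$. This contradicts the hypothesis.
\end{proof}

To handle infinite descending chains, we use Mostowski's theorem \cite{Mo}: there is a computable partial order $\trianglelefteq$ on $\N$ into which every countable partial order embeds.

\begin{proof}[Proof of Theorem \ref{thm:enum}]
Let $(P,\leq)$ be locally countable, and enumerate it as $\{p_\xi\mid\xi<\lambda\}$ with $\lambda\leq\cc$. Let $P_\xi$ be the downward closure of $\{p_\eta\mid\eta<\xi\}$. Then $|P_\xi|<\cc$ for $\xi<\lambda$.

We will assign two sets $S_p$ and $A_p$ to each $p\in P$. Call $S_q$ \emph{foreign to $p$} if $q\neq p$, and call $A_q$ \emph{foreign to $p$} if $p\not\leq q$. We maintain two conditions on the sets defined so far.
\begin{enumerate}
\item $S_p\leq_1A_p$, and $A_q\leq_1A_p$ whenever $q\leq p$.
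\item $S_p$ is not enumeration reducible to any finite join of sets foreign to $p$.
\end{enumerate}
These suffice. Indeed, if $p\not\leq q$, then $S_p\leq_eA_p$ and $S_p\not\leq_eA_q$, and so $A_p\not\leq_eA_q$.

Both conditions are preserved at limit stages. So suppose that $S_p$ and $A_p$ have been defined for all $p\in P_\xi$. Let $D=\{q\mid q\leq p_\xi\}$, which is countable. We call the elements of $P_\xi$ \emph{old} and those of $D\setminus P_\xi$ \emph{new}. No new element lies below an old one.

\smallskip
\emph{Step 1: the sets $S_p$.} We treat the new elements $p$ one at a time. Take every $B_n$ to be empty, and consider the candidates $U_\alpha^\N$ for $\alpha\in2^\N$. They are pairwise distinct. Fewer than $\cc$ of them are enumeration reducible to a finite join of sets already defined, and we discard those.

Next, let $S_q$ be already defined, and let $Z$ be a finite join of already defined sets foreign to $q$. By (2) and Lemma \ref{lem:sandwich}, only countably many $\alpha$ satisfy $S_q\leq_eZ\oplus U_\alpha^\N$, and we discard those as well. There are fewer than $\cc$ pairs $(q,Z)$, so some candidate survives. Taking it as $S_p$ preserves (2).

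\smallskip
\emph{Step 2: the sets $A_p$.} Fix an embedding $\pi$ of $(D,\leq)$ into $(\N,\trianglelefteq)$. Put
\[ B_n=\begin{cases}A_q&\text{if $n=\pi(q)$ for an old $q\in D$,}\\ S_q&\text{if $n=\pi(q)$ for a new $q\in D$,}\\ \emptyset&\text{otherwise.}\end{cases} \]
For each new $p$, let $R_p$ be the computable set $\{n\mid n\trianglelefteq\pi(p)\}$. We will choose a single $\alpha\in2^\N$ and set
\[ A_p=U_\alpha^{R_p}\oplus\emptyset\quad\text{for every new }p. \]

Condition (1) holds for any choice of $\alpha$. If $q\leq p$ and $p$ is new, then $\pi(q)\in R_p$, and so $B_{\pi(q)}\leq_1A_p$. This gives $S_p\leq_1A_p$, and it gives $A_q\leq_1A_p$ when $q$ is old. When $q$ is new, we use the fact that $R_q\subseteq R_p$. Fix each even number that codes a pair $(\sigma,k)$ with $|\sigma|\in R_q$, and send every other number $j$ to $2j+1$. This is a one-one reduction of $A_q$ to $A_p$.

It remains to choose $\alpha$ so that (2) holds. An instance of (2) is specified by an element $p\in P_\xi\cup D$, a finite join $Z$ of sets foreign to $p$ that were defined before Step 2, and new elements $r_1,\ldots,r_m$ with $p\not\leq r_j$ for each $j$. Let $R=R_{r_1}\cup\cdots\cup R_{r_m}$. Each $A_{r_j}$ is enumeration reducible to $U_\alpha^R$, so it is enough to ensure that
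\begin{equation}\label{eq:req}
S_p\not\leq_eZ\oplus U_\alpha^R.
\end{equation}
Suppose that $n\in R$ and $B_n\neq\emptyset$. Then $n=\pi(q)$ for some $q$ that lies below some $r_j$. Hence $p\not\leq q$, and $B_n$ is an already defined set foreign to $p$. By (2) for the sets already defined, the hypothesis of Lemma \ref{lem:sandwich} holds with $Y=S_p$. So \eqref{eq:req} fails for only countably many $\alpha$.

There are fewer than $\cc$ instances, and so some $\alpha$ satisfies all of them. This completes the recursion.
\end{proof}

Note that the embedding is at the same time an embedding into the one-one degrees, and into the degrees of every reducibility between $\leq_1$ and $\leq_e$.

The enumeration degrees are themselves locally countable and of size $\cc$. Thus Sacks's conjecture reduces to a single instance.

\begin{cor}
Every locally countable partial order of size at most $\cc$ embeds into the Turing degrees if and only if the enumeration degrees do.
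\end{cor}

A set of degrees is \emph{independent} if none of its members lies below a finite join of the others. Groszek and Slaman \cite{GS} showed that there can be a maximal independent set of Turing degrees of size less than $\cc$. Step 1 above shows that every independent set of fewer than $\cc$ enumeration degrees can be enlarged, and so this cannot happen for $\leq_e$.

\begin{cor}
Every maximal independent set of enumeration degrees has size $\cc$.
\end{cor}

\section{The limits of the coding}\label{sec:final}

It is natural to ask whether a better layout would show that $\leq_1$ is universal. It would not. The reason is the analogue for quasi-orders of the obstruction found by Marks \cite{M2}.

Let $X$ be the space of $\{0,1\}$-labelings of the tree of finite strings over $\{a,b\}$. Let $\varphi_a$ and $\varphi_b$ pass to the left and right subtrees. Suppose that $F\from X\to2^\N$ is not constant, and that there are computable maps $e_a$ and $e_b$ with
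\[ F(\varphi_j(y))=F(y)\circ e_j\quad\text{for all }y\in X\text{ and }j\in\{a,b\}. \]
Choose $u\in\N$ and $x^0,x^1\in X$ with $F(x^0)(u)=0$ and $F(x^1)(u)=1$. Given any $Z\in2^\N$, there is a $y\in X$ whose subtree at $a^nb$ is $x^{Z(n)}$ for every $n$. Then
\[ Z(n)=F(y)(e_a^n(e_b(u)))\quad\text{for all }n. \]
The positions $e_a^n(e_b(u))$ are distinct, since this holds for every $Z$. So every set is one-one reducible to some $F(y)$. If we add to $X$ one point incomparable with all others, there is nowhere left to send it.

A proof that $\leq_1$ is universal would therefore need one-one reductions that vary with the point $y$. In the proof of Theorem \ref{thm:btt} we avoided this, because the $n$-fold composite of a bounded reduction need not have a bound independent of $n$. The following case of Williams's question remains.

\begin{problem}
Is $\leq_1$ a universal countable Borel quasi-order?
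\end{problem}

\begin{thebibliography}{99}

\bibitem{DK} R.~Dougherty and A.~S. Kechris, \emph{How many Turing degrees are there?}, Computability theory and its applications, Contemp. Math., vol.~257, Amer. Math. Soc., 2000, pp.~83--94.

\bibitem{Er} Yu.~L. Ershov, \emph{The upper semilattice of numerations of a finite set}, Algebra and Logic \textbf{14} (1975), 159--175.

\bibitem{GS} M.~J. Groszek and T.~A. Slaman, \emph{Independence results on the global structure of the Turing degrees}, Trans. Amer. Math. Soc. \textbf{277} (1983), 579--588.

\bibitem{HL} K.~Higuchi and P.~Lutz, \emph{A note on a conjecture of Sacks: it is harder to embed height three partial orders than height two partial orders}, arXiv:2309.01876.

\bibitem{J} C.~G. Jockusch, Jr., \emph{Semirecursive sets and positive reducibility}, Trans. Amer. Math. Soc. \textbf{131} (1968), 420--436.

\bibitem{Kal} I.~Sh. Kalimullin, \emph{Definability of the jump operator in the enumeration degrees}, J. Math. Log. \textbf{3} (2003), 257--267.

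\bibitem{K} A.~S. Kechris, \emph{Classical descriptive set theory}, Graduate Texts in Mathematics, vol.~156, Springer, 1995.

\bibitem{LS} P.~Lutz and B.~Siskind, \emph{Part 1 of Martin's Conjecture for order-preserving and measure-preserving functions}, arXiv:2305.19646.

\bibitem{M1} A.~S. Marks, \emph{The universality of polynomial time Turing equivalence}, Math. Structures Comput. Sci. \textbf{28} (2018), 448--456.

\bibitem{M2} A.~S. Marks, \emph{Uniformity, universality, and computability theory}, J. Math. Log. \textbf{17} (2017); arXiv:1606.01976.

\bibitem{MSS} A.~S. Marks, T.~A. Slaman and J.~R. Steel, \emph{Martin's conjecture, arithmetic equivalence, and countable Borel equivalence relations}, Ordinal definability and recursion theory: the Cabal Seminar, vol.~III, Cambridge Univ. Press, 2016, pp.~493--519.

\bibitem{Mo} A.~Mostowski, \emph{\"Uber gewisse universelle Relationen}, Ann. Soc. Polon. Math. \textbf{17} (1938), 117--118.

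\bibitem{Pa} E.~A. Palyutin, \emph{Supplement to Yu.~L. Ershov's article ``The upper semilattice of numerations of a finite set''}, Algebra and Logic \textbf{14} (1975), 176--178.

\bibitem{Post} E.~L. Post, \emph{Recursively enumerable sets of positive integers and their decision problems}, Bull. Amer. Math. Soc. \textbf{50} (1944), 284--316.

\bibitem{Sacks} G.~E. Sacks, \emph{Degrees of unsolvability}, Annals of Mathematics Studies, vol.~55, Princeton Univ. Press, 1963.

\bibitem{St} T.~Steifer, \emph{On the nonuniversality of Turing equivalence}, arXiv:2612.13960.

\bibitem{W} J.~Williams, \emph{Universal countable Borel quasi-orders}, J. Symb. Log. \textbf{79} (2014), 928--954; arXiv:1306.1270.

\end{thebibliography}

\end{document}
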